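\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\df}{\,\mathrm{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Ein}{E_{\mathrm{in}}}
\newcommand{\Eex}{E_{\mathrm{ex}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}

\title{The exact decay rate of the eigenvalues of the Neumann--Poincar\'e operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fukushima, Kang and Miyanishi estimated the Neumann--Poincar\'e eigenvalues of domains with H\"older smooth boundaries, with an arbitrarily small loss in the exponent. They asked whether the loss can be removed and whether their exponents are optimal. We show that both answers are yes, in two and in three dimensions. In dimension three and higher we find the order of the eigenvalues of every bounded Lipschitz domain: the modulus of the $j$-th eigenvalue is comparable to the $j$-th largest of the numbers that measure how far the boundary is from flat on dyadic cubes. We also find the exact range of validity of Weyl's law. For a Lipschitz domain in three dimensions it holds if the curvature is square integrable, and otherwise $j^{1/2}|\lambda_j|\to\infty$.
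\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $\Omega\subset\R^{d+1}$ ($d\ge1$) is a bounded Lipschitz domain with outward unit normal $\nu$, and $\omega_{d+1}$ is the area of the unit sphere. We study the Neumann--Poincar\'e (NP) operator
\[
\K^*[f](x)=\frac1{\omega_{d+1}}\,\mathrm{p.v.}\int_{\pO}\frac{(x-y)\cdot\nu_x}{|x-y|^{d+1}}f(y)\df\sigma(y)
\]
on $H^{-1/2}(\pO)$ and its adjoint $\K$ on $H^{1/2}(\pO)$. Both are self-adjoint for suitable equivalent inner products, with spectrum in $[-1/2,1/2]$ \cite{KPS}. Let $N_\pm(t)$ be the dimension of the spectral subspace for $\{\pm\lambda>t\}$, let $N=N_++N_-$, and put
\[
|\lambda_j|=\inf\{t>0: N(t)<j\}.
\]
When $\K^*$ is compact, these are the moduli of its eigenvalues in descending order. We write $X\lesssim Y$ if $X\le CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. Constants may depend on $\Omega$.

For $C^{2,\alpha}$ boundaries in three dimensions, Miyanishi \cite{Mi} proved the Weyl law $|\lambda_j|\sim Cj^{-1/2}$. Miyanishi and Rozenblum \cite{MR} separated the positive and the negative eigenvalues of smooth surfaces, and remainder estimates for smooth surfaces of positive curvature are given in \cite{JKM}. For less regular boundaries, Fukushima, Kang and Miyanishi \cite{FKM} proved that $|\lambda_j|=o(j^{-q+\eps})$ for every $\eps>0$, where
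\begin{equation}\label{q}
q=\begin{cases}\alpha/2&\text{if $d=2$ and $\pO$ is $C^{1,\alpha}$},\\ k-1+\alpha&\text{if $d=1$ and $\pO$ is $C^{k,\alpha}$}.\end{cases}
\end{equation}
In the plane this improved on \cite{MS,JL}. Axially symmetric eigenfunctions are treated in \cite{FK}. Two questions are left open in \cite{FKM}: whether $|\lambda_j|=O(j^{-q})$, and whether $q$ is optimal.

When $d\ge2$ we answer both by determining the order of $|\lambda_j|$ for each individual domain. For every closed dyadic cube $Q\subset\R^{d+1}$ of side $\ell(Q)\le1$ that meets $\pO$, set
\[
\beta(Q)=\inf_{\Pi}\frac{|(\Omega\triangle\Pi)\cap3Q|}{|3Q|},
\]
where $\Pi$ runs over half-spaces. This is a version of the flatness numbers of P.~Jones \cite{PJ}. Their descending rearrangement is
\[
\beta_j=\inf\{t>0:\mm(t)<j\},\qquad \mm(t)=\#\{Q:\beta(Q)>t\}.
\]
Our main result is the following.

\begin{theo}\label{main}
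Let $d\ge2$ and let $\Omega\subset\R^{d+1}$ be a bounded Lipschitz domain. Then
\[
|\lambda_j|\asymp\beta_j\qquad(j=1,2,\dots).
\]
In particular, $\K^*$ is compact on $H^{-1/2}(\pO)$ if and only if $\beta_j\to0$.
\end{theo}

\begin{coro}\label{holder}
Let $d\ge2$ and $0<\alpha\le1$. If $\pO$ is $C^{1,\alpha}$, then $|\lambda_j|=O(j^{-\alpha/d})$. There is a $C^{1,\alpha}$ domain for which $|\lambda_j|\asymp j^{-\alpha/d}$.
\end{coro}

The next theorem says exactly when Weyl's law holds. We say that $\pO$ is $W^{2,d}$ if it is locally the graph of a Lipschitz function of class $W^{2,d}$. The second fundamental form $L_x$ then exists for almost every $x$. We choose its sign so that $L_x=I$ for the unit ball, and for a unit tangent vector $\theta$ we put
\[
\kappa(x,\theta)=\tr L_x-L_x\theta\cdot\theta .
\]

\begin{theo}\label{weyl}
Let $d\ge2$ and let $\Omega\subset\R^{d+1}$ be a bounded Lipschitz domain. If $\pO$ is $W^{2,d}$, then
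\[
\lim_{t\to0}t^dN_\pm(t)=C_\pm:=\frac1{d(8\pi)^d}\int_{\pO}\int_{S^{d-1}}\max\{\pm\kappa(x,\theta),0\}^d\df\theta\df\sigma(x),
\]
and $C_++C_->0$. If $\pO$ is not $W^{2,d}$, then $j^{1/d}|\lambda_j|\to\infty$.
\end{theo}

Thus for every bounded Lipschitz domain in $\R^3$,
\[
\lim_{j\to\infty}j|\lambda_j|^2=\frac1{512\pi}\int_{\pO}(3k_1^2+2k_1k_2+3k_2^2)\df\sigma,
\]
where $k_1,k_2$ are the principal curvatures and the right side is read as $+\infty$ if $\pO$ is not $W^{2,2}$. For $C^{2,\alpha}$ surfaces, the Gauss--Bonnet theorem identifies this with the constant of \cite{Mi}. Theorem \ref{weyl} covers all $C^{1,1}$ surfaces, and also some that are not $C^1$.

Theorem \ref{main} is false for $d=1$, since the eigenvalues of an ellipse decay exponentially. In the plane we settle the two questions of \cite{FKM} as follows.

\begin{theo}\label{plane}
Let $d=1$, let $k\ge1$ be an integer, and let $0<\alpha\le1$.
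\begin{enumerate}
\item[(i)] If $\pO$ is $C^{k,\alpha}$, then $|\lambda_j|=O(j^{-k+1-\alpha})$. If $\alpha=1$, then even $|\lambda_j|=o(j^{-k})$.
\item[(ii)] If $\alpha<1$, there is a $C^{k,\alpha}$ domain with $|\lambda_j|\asymp j^{-k+1-\alpha}$. For any positive sequence $\eps_j\to0$, there is a $C^{k+1}$ domain with $|\lambda_j|\ge\eps_jj^{-k}$ for infinitely many $j$.
\end{enumerate}
\end{theo}

We do not determine the order of $|\lambda_j|$ for each individual planar domain. The closest result in that direction is due to G.~Jones \cite{GJ}, who characterized Schatten class Grunsky operators by the Besov regularity of the conformal map.

The estimates in \cite{FKM} come from Sobolev norms of iterated kernels. We instead compare the Dirichlet energies on the two sides of $\pO$ through a reflection. Ahlfors \cite{Ah} used quasiconformal reflections in this way to bound the first nontrivial eigenvalue in the plane. The energy inequalities we need are of the type found in \cite{KSS,Ik}. They reduce $\K$ to a Toeplitz operator, which we estimate as Luecking did \cite{Lu}. The planar reflection comes from a pseudoanalytic extension in the sense of Dyn'kin \cite{Dy}.

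Our lower bound adapts the methods of Janson--Wolff \cite{JW} and Rochberg--Semmes \cite{RS} for commutators of singular integrals. The space $W^{2,d}$ plays the role that $W^{1,d}$ has for commutators \cite{CST,FSZ}. Both methods control averages of eigenvalues. We pass to individual eigenvalues by showing that $j^{1/d}\beta_j$ is almost increasing. The proof of Theorem \ref{weyl} uses strong convergence of projections under blow-up, which also appears in recent work of Jung \cite{Ju} on the essential spectrum.

Section \ref{s2} contains the reduction to a Toeplitz operator, for all $d\ge1$. Theorem \ref{main} and Corollary \ref{holder} are proved in Section \ref{s3}, Theorem \ref{weyl} in Section \ref{s4}, and Theorem \ref{plane} in Section \ref{s5}.

\section{Reduction to a Toeplitz operator}\label{s2}

\subsection{The energy form}

Put $\delta(x)=\operatorname{dist}(x,\pO)$. For $f\in H^{1/2}(\pO)$, let $u$ be the harmonic extension of $f$ to both sides of $\pO$ that tends to $0$ at infinity if $d\ge2$ and is bounded there if $d=1$. Set
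\[
\Ein[f]=\int_\Omega|\nabla u|^2,\qquad \Eex[f]=\int_{\R^{d+1}\setminus\overline\Omega}|\nabla u|^2,\qquad E=\Ein+\Eex.
\]
We use the following classical facts \cite{KPS,ML}. The form $E$ defines an equivalent norm on $H^{1/2}(\pO)$. With respect to $E$, the operator $\K$ is the self-adjoint operator of the form $\frac12(\Eex-\Ein)$. If $d=1$, both statements hold modulo constants, which removes one eigenvalue $1/2$. Finally, $\Eex[f]$ is at most the energy of any exterior $H^1$ extension of $f$ with bounded support.

For a self-adjoint operator $T$, define $N_\pm(t;T)$ and $N(t;T)$ as for $\K$. We often use Ky Fan's inequality $N_\pm(s+t;S+T)\le N_\pm(s;S)+N_\pm(t;T)$. Spaces are complexified when convenient.

Let $\Hc(\Omega)$ be the space of gradients of harmonic functions in $H^1(\Omega)$. Extending by zero, we view it as a closed subspace of $L^2(\R^{d+1})^{d+1}$, with orthogonal projection $P$. The map $f\mapsto\nabla u|_\Omega$ identifies $\{f:\int_{\pO}f\df\sigma=0\}$, normed by $\Ein^{1/2}$, with $\Hc(\Omega)$. Let $\Q$ be the operator of the form $\Eex-\Ein$ on $\Hc(\Omega)$. Since $E\ge\Ein$, the min-max principle gives
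\begin{equation}\label{NQ}
N(t)\le N(2t;\Q)+C.
\end{equation}
If $\Q$ is compact, then $E/\Ein$ is as close to $2$ as we wish on a subspace of finite codimension. In that case, for $0<\eps<1$,
\begin{equation}\label{NQ2}
N_\pm((4+\eps)t;\Q)-C_\eps\le N_\pm(t)\le N_\pm((4-\eps)t;\Q)+C_\eps.
\end{equation}
For a bounded function $a$ on $\Omega$ whose values are real numbers or real symmetric matrices, let $T_a=PaP$ be the Toeplitz operator on $\Hc(\Omega)$.

\subsection{Reflections and eigenvalue estimates}

A \emph{reflection} is a bi-Lipschitz map $R$ from an open neighborhood $U$ of $\pO$ onto another one, which fixes $\pO$ pointwise and exchanges its two sides. Let $R'$ be its Jacobian matrix. We put
\[
A=|\det R'|\,(R'^{\,T}R')^{-1}\ \text{ on }U\cap\Omega,\qquad A=I\ \text{ on }\Omega\setminus U,\qquad b=A-I.
\]
The Dirichlet integral of $v\circ R^{-1}$ over $R(U\cap\Omega)$ equals $\int_{U\cap\Omega}A\nabla v\cdot\nabla v$.

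\begin{lemm}\label{energy}
For every reflection there is an operator $S\ge0$, with $\tr S^r<\infty$ for all $r>0$, such that
\[
T_b-CT_{|b|^2}-S\le\Q\le T_b+S.
\]
\end{lemm}

\begin{proof}
Take $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $\pO$. The set $F=\supp\nabla\chi\cup R(\supp\nabla\chi)$ is compact and disjoint from $\pO$. Let $S$ be the operator of the form $S[f]=C\int_F(|u|^2+|\nabla u|^2)$, with $C$ large. By interior estimates, $f\mapsto u$ is bounded into every Sobolev space on a smooth neighborhood of $F$. Hence $\tr S^r<\infty$ for all $r>0$.

The function $(\chi u)\circ R^{-1}$, extended by zero, is an exterior extension of $f$. So
\[
\Eex[f]\le\int_\Omega A\nabla u\cdot\nabla u+S[f],
\]
which is the upper bound.

Next let $w=\chi\cdot(u\circ R)$ in $\Omega$. It has trace $f$, so $\int_\Omega\nabla w\cdot\nabla u=\Ein[f]$. Since $A\nabla w\cdot\nabla w\ge2\nabla w\cdot\nabla u-A^{-1}\nabla u\cdot\nabla u$, we get
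\[
\Eex[f]+S[f]\ge\int_\Omega A\nabla w\cdot\nabla w\ge\Ein[f]+\int_\Omega(I-A^{-1})\nabla u\cdot\nabla u.
\]
The lower bound follows because $I-A^{-1}=b-bA^{-1}b$.
\end{proof}

Decompose $\Omega$ into dyadic Whitney cubes $W$, so that $2W\subset\Omega$ and $\delta\asymp\ell(W)$ on $W$. Write $a_W=\|a\|_{L^\infty(W)}$.

\begin{lemm}\label{toeplitz}
For $0<r\le1$ and $t>0$ we have $N(2t;T_a)\le C_r\sum_{a_W>t}(a_W/t)^r$.
\end{lemm}

\begin{proof}
The restriction of harmonic functions from $L^2(2W)$ to $L^2(W)$ factors through every Sobolev space on $W$. By scaling, $\tr T_{1_W}^r\le C_r$ uniformly in $W$. Let $Y=\sum_{a_W>t}a_WT_{1_W}$, where we may assume that the sum is finite. Then $\pm T_a\le t+Y$, so $N(2t;T_a)\le2t^{-r}\tr Y^r$. It remains to use the inequality $\tr(\sum Y_i)^r\le\sum\tr Y_i^r$, valid for $Y_i\ge0$ and $0<r\le1$ \cite{Mc}.
\end{proof}

Lemma \ref{energy} gives $\pm\Q\le CT_{|b|}+S$. Together with \eqref{NQ} and Lemma \ref{toeplitz}, this shows that for every reflection and every $0<r\le1$,
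\begin{equation}\label{count}
N(Ct)\le C_r\Big(1+t^{-r}+\sum_{b_W>t}(b_W/t)^r\Big)\qquad(t>0).
\end{equation}

\section{Proof of Theorem \ref{main}}\label{s3}

In this section and the next, $d\ge2$.

\subsection{Regularity of the flatness numbers}

We write $B(x,r)$ for balls in $\R^{d+1}$ and $D=D(z,r)$ for balls in $\R^d$. For $x\in\pO$ and a function $g$ on $D$, put
\[
\beta(x,r)=\min_\Pi\frac{|(\Omega\triangle\Pi)\cap B(x,r)|}{r^{d+1}},\qquad
\beta_g(D)=\beta_g(z,r)=\min_{a\text{ affine}}\frac1{r^{d+1}}\int_D|g-a|.
\]
A \emph{chart} consists of orthonormal coordinates $(x',x_{d+1})$, a Lipschitz function $\varphi$ on $\R^d$, and a ball $D_0$. We require that $\Omega$ coincide with $\{x_{d+1}<\varphi(x')\}$ near the graph of $\varphi$ over $\overline{3D_0}$. We write $\hat z=(z,\varphi(z))$. Fix finitely many charts whose graphs over $D_0$ cover $\pO$.

For $z\in2D_0$ and small $r$ we have
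\begin{equation}\label{compare}
\beta(\hat z,r)\le\beta_\varphi(z,r)\lesssim\beta(\hat z,Cr).
\end{equation}
The first inequality is clear. For the second, rescale so that $\hat z=0$ and $r=1$, and let $H=2\operatorname{Lip}\varphi+1$. For $|y|\le1$, the unit balls about $(y,-H)$ and $(y,H)$ lie in $\Omega$ and in its complement, respectively. We may assume that $\beta(0,C)$ is small, since $\beta_\varphi\lesssim1$. An optimal $\Pi$ then contains all the points $(y,-H)$ and none of the points $(y,H)$. So $\Pi=\{x_{d+1}<a(x')\}$ with $|a|\le H$ on $D(0,1)$, and the inequality follows.

Call a family of balls in $\R^d$ \emph{admissible} if their radii have the form $c2^{-k}$, with $c$ fixed, and the balls of each radius have uniformly bounded overlap. We record three facts.
\begin{enumerate}
\item[(a)] To each cube $Q$, with finitely many exceptions, we can assign a chart and a small ball $D_Q$ centered in $D_0$ such that $\beta(Q)\lesssim\beta_\varphi(D_Q)$. The balls assigned to each chart form an admissible family.
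\item[(b)] In an admissible family of small balls centered in $2D_0$, we have $\#\{D:\beta_\varphi(D)>Ct\}\lesssim\mm(t)$.
\item[(c)] In an admissible family of balls contained in $2D_0$, we have $\#\{D:\beta_g(D)>t\}\lesssim t^{-d}\|\nabla^2g\|_{L^d(2D_0)}^d$.
\end{enumerate}
For (a), take $\hat z\in Q$ and $D_Q=D(z,C\ell(Q))$, and use \eqref{compare}. For (b), note that $B(\hat z,Cr)\subset3Q$ for a dyadic cube $Q\ni\hat z$ with $\ell(Q)\asymp r$, and that each $Q$ arises boundedly often.

For (c), let $\mathcal M$ be the maximal function of $|\nabla^2g|1_{2D_0}$. By the Poincar\'e inequality,
\begin{equation}\label{poincare}
\beta_g(D)\lesssim r_D\mathcal M(z)\qquad(z\in D),
\end{equation}
where $r_D$ is the radius of $D$. So the number in (c) is at most
\[
C\int\sum_{D\ni z,\ r_D\gtrsim t/\mathcal M(z)}r_D^{-d}\df z\lesssim t^{-d}\|\mathcal M\|_{L^d}^d,
\]
and the maximal theorem applies because $d>1$.

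\begin{lemm}\label{decomp}
Let $s>0$ and $\mm(s)<\infty$. In each chart there is a smooth function $g$ on $2D_0$ such that
\[
\|\nabla^2g\|^d_{L^d(2D_0)}\lesssim s^d(1+\mm(s)),\qquad|\varphi-g|\lesssim s,\qquad\beta_{\varphi-g}(D)\lesssim s\quad(D\subset2D_0).
\]
\end{lemm}

\begin{proof}
Let $r_k=2^{-k}$ for $k\ge k_0$, where $k_0$ is large and fixed. Let $\varphi_k$ be the mollification of $\varphi$ at scale $r_k$ by an even kernel supported in the unit ball, and let $\Delta_k=\varphi_{k+1}-\varphi_k$. With $C$ as in (b), consider the open sets
\[
V_k=\{z\in2D_0:\beta_\varphi(z,r_k)>Cs\}.
\]
Mollification preserves affine functions. Hence on $2D_0\setminus V_k$,
\begin{equation}\label{good}
|\nabla^i\Delta_k|\lesssim sr_k^{1-i}\quad(i=0,1,2),\qquad|\nabla^2\varphi_k|+|\nabla^2\varphi_{k+1}|\lesssim s/r_k.
\end{equation}

Let $Z_k$ be a maximal $r_k$-separated subset of $V_k$. By (b), $\sum_k\#Z_k\lesssim\mm(s)$. Choose smooth functions $0\le\chi_k\le1$ that equal $1$ on $V_k$, are supported within distance $2r_k$ of $Z_k$, and satisfy $|\nabla^i\chi_k|\lesssim r_k^{-i}$. Only finitely many are nonzero. Put $g=\varphi_{k_0}+\sum_k\chi_k\Delta_k$. Summation by parts gives
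\begin{align*}
\nabla^2g={}&(1-\chi_{k_0})\nabla^2\varphi_{k_0}+\sum_k(\chi_k-\chi_{k+1})\nabla^2\varphi_{k+1}\\
&+\sum_k\big(\nabla\chi_k\otimes\nabla\Delta_k+\nabla\Delta_k\otimes\nabla\chi_k+\Delta_k\nabla^2\chi_k\big).
\end{align*}
The function $\chi_k-\chi_{k+1}$ vanishes on $V_k\cap V_{k+1}$, and the derivatives of $\chi_k$ vanish on $V_k$. So \eqref{good} applies to every term that is not zero, and
\[
|\nabla^2g|\lesssim s\Big(1+\sum_kr_k^{-1}1_{\supp\chi_k}\Big).
\]
The last sum is comparable to its largest term, and $|\supp\chi_k|\lesssim r_k^d\,\#Z_k$. This gives the first estimate.

Next, $\varphi-g=\sum_kh_k$ with $h_k=(1-\chi_k)\Delta_k$. By \eqref{good}, $|h_k|\lesssim sr_k$ and $|\nabla^2h_k|\lesssim s/r_k$ on $2D_0$. Thus $\beta_{h_k}(D)\lesssim s\min\{r_k/r_D,r_D/r_k\}$. Summing over $k$ gives the other two estimates.
\end{proof}

\begin{prop}\label{regular}
\begin{enumerate}
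\item[(i)] For $1\le j\le J$ we have $0<\beta_j\lesssim(J/j)^{1/d}\beta_J$. In particular, $\beta_J\gtrsim J^{-1/d}$.
\item[(ii)] If $\pO$ is $W^{2,d}$, then $\beta_j\lesssim j^{-1/d}$. Otherwise $j^{1/d}\beta_j\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The boundary is not flat near a point of $\pO$ farthest from the origin. So $\beta(Q)>0$ for infinitely many $Q$, and every $\beta_j$ is positive.

Let $s=\beta_J$, so that $1+\mm(s)\le J$. By (a), Lemma \ref{decomp} and (c),
\[
\mm(t)\le C_0+C_0(s/t)^dJ\qquad(t\ge C_0s).
\]
Take $t=C_1(J/j)^{1/d}s$ with $C_1$ large. Then $\mm(t)<j$, and so $\beta_j\le t$, whenever $j>2C_0$. The finitely many remaining $j$ are covered by enlarging the constant, since $0<\beta_j\le1$.

(ii) If $\pO$ is $W^{2,d}$, choose the charts so that $\varphi\in W^{2,d}(2D_0)$. Then (a) and (c) give $\mm(t)\lesssim1+t^{-d}$. Conversely, suppose that $j^{1/d}\beta_j$ is bounded along a subsequence. Apply Lemma \ref{decomp} with $s=\beta_j$ along it. The resulting functions $g$ converge uniformly to $\varphi$, and their Hessians are bounded in $L^d$. Hence $\varphi\in W^{2,d}(2D_0)$.
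\end{proof}

\subsection{Construction of a reflection}

Fix a radial $\eta\in C^\infty(\R^{d+1})$ with integral $1$ that is positive in the open unit ball and zero outside it. Put $\eta_s=s^{-d-1}\eta(\cdot/s)$ and $\Psi(\tau)=\int_{\{y_{d+1}>\tau\}}\eta$. Then $\Psi$ is a diffeomorphism of $(-1,1)$ onto $(0,1)$. If $\rho_\Pi$ is the signed distance to the boundary of a half-space $\Pi$, negative in $\Pi$, then $\eta_s*1_\Pi=\Psi(\rho_\Pi/s)$. This suggests defining, for $s>\delta(x)$,
\begin{equation}\label{defR}
\rho(x,s)=s\,\Psi^{-1}\big(\eta_s*1_\Omega(x)\big),\qquad R(x)=x-2(\rho\nabla_x\rho)(x,2\delta(x)).
\end{equation}
We set $R(x)=x$ on $\pO$. For a half-space $\Pi$, the formula gives the mirror reflection $R_\Pi$.

\begin{lemm}\label{reflect}
If $\beta_j\to0$, then $R$ is a reflection on $U=\{\delta<\delta_0\}$ for small $\delta_0$. Moreover $|b(x)|\lesssim\beta(\bar x,20\delta(x))$ almost everywhere, where $\bar x$ is a point of $\pO$ nearest to $x$.
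\end{lemm}

\begin{proof}
Fix $x_0\notin\pO$ and let $r=\delta(x_0)$. Let $\eps=\beta(\bar x_0,20r)$, with optimal half-space $\Pi$. Since $\beta_j\to0$, the number $\eps$ is uniformly small when $r$ is small.

A small ball centered on $\pO$ has a fixed proportion of its volume on each side of $\pO$, and the same is true for $\partial\Pi$. So, near $\bar x_0$, a point of either boundary at distance $\tau$ from the other contributes a volume $\gtrsim\tau^{d+1}$ to $\Omega\triangle\Pi$. It follows that the signed distances of $\Omega$ and $\Pi$ differ by $O(\eps^{1/(d+1)}r)$ on $B(\bar x_0,4r)$.

Consider the open set $\mathcal A=\{x\in B(\bar x_0,4r):\delta(x)>r/2\}$. For $x\in\mathcal A$ and $s=2\delta(x)$ we have $B(x,s)\subset B(\bar x_0,12r)$ and $|\rho_\Pi(x)|\le3s/4$. At such points, the derivatives of order $i\ge0$ of $\eta_s*(1_\Omega-1_\Pi)$ in $(x,s)$ are $O(\eps r^{-i})$. Hence those of $\rho-\rho_\Pi$ are $O(\eps r^{1-i})$. As $\delta$ is Lipschitz, $R$ is locally Lipschitz in $\mathcal A$, and
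\begin{equation}\label{close}
|R-R_\Pi|\lesssim\eps r,\qquad|R'-R_\Pi'|\lesssim\eps\qquad\text{a.e. in }\mathcal A.
\end{equation}
Since $R_\Pi'$ is orthogonal, this gives the bound on $b$. It also shows that $R(x_0)$ lies in $\mathcal A$, on the side of $\pO$ opposite to $x_0$.

Apply \eqref{close} near $x_0$ and near $R(x_0)$. We find that close to $\pO$ the maps $F_1=R-\mathrm{id}$ and $F_2=R\circ R-\mathrm{id}$ have local Lipschitz constants at most $c_1=C$ and $c_2=1/2$ off $\pO$. They also satisfy $|F_i|\le c_i\delta$. Let $x,y$ be close to $\pO$. Either the segment $[x,y]$ stays close to $\pO$ without meeting it, or $|x-y|\ge\delta(x)+\delta(y)$. In both cases $|F_i(x)-F_i(y)|\le c_i|x-y|$. Thus $R$ is Lipschitz, and
\[
|x-y|\le2|R(R(x))-R(R(y))|\lesssim|R(x)-R(y)|.
\]
Finally, $R(U)$ is open by invariance of domain.
\end{proof}

\subsection{Recovering flatness from the kernel}

\begin{lemm}\label{lower}
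Suppose that $\K$ is compact. In any chart, let $\mathcal F$ be an admissible family of at most $J$ small balls centered in $D_0$. Then
\[
\frac1J\sum_{D\in\mathcal F}\beta_\varphi(D)\lesssim\sum_{M\le J}\Big(\frac MJ\Big)^{3/4}|\lambda_M|,
\]
where $M$ runs over $1,2,4,\dots$.
\end{lemm}

\begin{proof}
We work in $\dot H^{1/2}=\dot H^{1/2}(\R^d)$, which embeds in $L^{2d/(d-1)}$ because $d\ge2$. Take $\zeta\in C_c^\infty(3D_0)$ with $\zeta=1$ on $2D_0$. Identifying $z$ with $\hat z$, define $T=\zeta\K\zeta$ on $\dot H^{1/2}$. It is a product of $\K$ and two bounded maps, so its singular values satisfy $s_j(T)\lesssim|\lambda_j|$. For $y\ne z$ in $2D_0$, its kernel is
\[
-\frac1{\omega_{d+1}}\frac{\varphi(z)-\varphi(y)-\nabla\varphi(y)\cdot(z-y)}{|\hat z-\hat y|^{d+1}}.
\]

\emph{Step 1: removing the denominator.} Let $D\in\mathcal F$ have radius $r$, and let $D'=D+4re_1$. Let $\theta_D$ be a standard smooth bump on $D'$ with integral $1$. The function
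\[
a_D(z)=\int\big(\varphi(y)+\nabla\varphi(y)\cdot(z-y)\big)\theta_D(y)\df y
\]
is affine. For $z\in D$ and $y\in D'$, the vector $Z=(\hat z-\hat y)/r$ stays in a fixed annulus. There we can write $|Z|^{d+1}=\int e^{i\xi\cdot Z}w(\xi)\df\xi$ with a fixed Schwartz function $w$. Multiplying the kernel by $|Z|^{d+1}\theta_D(y)$ and integrating, we obtain
\begin{equation}\label{JW}
\beta_\varphi(D)\le r^{-d-1}\int_D|\varphi-a_D|\lesssim\int|w(\xi)|\,\Big|\int T[f_D]\,g_D\df z\Big|\df\xi,
\end{equation}
where
\[
f_D(y)=r^{\frac{d+1}2}e^{-i\xi\cdot\hat y/r}\theta_D(y),\qquad
g_D(z)=r^{-\frac{d+1}2}e^{i\xi\cdot\hat z/r}\operatorname{sgn}(\varphi-a_D)(z)1_D(z).
\]
Fix $\xi$ from now on.

\emph{Step 2: the functions $f_D$.} Given scalars $c_D$, let $u_k$ be the sum of $c_Df_D$ over the balls of radius $c2^{-k}$, and let $\gamma_k$ be the $\ell^2$ norm of the corresponding coefficients. By bounded overlap,
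\[
\|u_k\|_2\lesssim2^{-k/2}\gamma_k,\qquad\|\nabla u_k\|_2\lesssim(1+|\xi|)2^{k/2}\gamma_k.
\]
For $l\ge k$ it follows that
\[
|\langle u_k,u_l\rangle_{\dot H^{1/2}}|\lesssim\|\nabla u_k\|_2\|u_l\|_2\lesssim(1+|\xi|)2^{(k-l)/2}\gamma_k\gamma_l.
\]
Summing over $k,l$ and dualizing, we get
\begin{equation}\label{bessel}
\sum_D|\langle f_D,v\rangle_{\dot H^{1/2}}|^2\lesssim(1+|\xi|)\|v\|^2_{\dot H^{1/2}}.
\end{equation}

\emph{Step 3: the functions $g_D$.} We claim that for $M\le J$ and orthonormal $v_1,\dots,v_M$ in $\dot H^{1/2}$,
\begin{equation}\label{weakbessel}
\sum_{D\in\mathcal F}\sum_{i=1}^M\Big|\int v_ig_D\Big|^2\lesssim M(J/M)^{1/d}.
\end{equation}
Let $\Lambda=(J/M)^{1/d}$. Write $g_D=g_D'+g_D''$, where $g_D''=(\int g_D)1_{\Lambda D}/|\Lambda D|$. The Sobolev inequality gives $\|g_D\|_{\dot H^{-1/2}}\lesssim1$ and $\|g_D''\|_{\dot H^{-1/2}}^2\lesssim\Lambda^{1-d}$. So the functions $g''_D$ contribute at most $CJ\Lambda^{1-d}=CM\Lambda$ to \eqref{weakbessel}.

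For $g_D'$, the Cauchy--Schwarz inequality gives
\[
\Big|\int vg_D'\Big|^2\lesssim\Lambda^{-d}r_D^{-d-1}\int_D\int_{\Lambda D}|v(z)-v(y)|^2\df y\df z.
\]
A pair $(z,y)$ occurs only for $r_D\ge|z-y|/(2\Lambda)$, and only boundedly often for each radius. Hence
\[
\sum_D\Big|\int vg_D'\Big|^2\lesssim\Lambda\iint\frac{|v(z)-v(y)|^2}{|z-y|^{d+1}}\df y\df z\lesssim\Lambda\|v\|_{\dot H^{1/2}}^2.
\]
So the functions $g_D'$ also contribute at most $CM\Lambda$, and the claim follows.

\emph{Step 4: summation.} Split the Schmidt expansion of $T$ as $\sum_{M\le J}T_M+T'$, where $T_M$ contains the indices $M\le j<2M$. Then $T_M$ has rank at most $M$ and norm at most $s_M(T)$, and $\|T'\|\le s_J(T)$. By \eqref{bessel}, \eqref{weakbessel} and the Cauchy--Schwarz inequality,
\[
\sum_D\Big|\int T_M[f_D]g_D\Big|\lesssim(1+|\xi|)|\lambda_M|M\Big(\frac JM\Big)^{\frac1{2d}}\le(1+|\xi|)J\Big(\frac MJ\Big)^{3/4}|\lambda_M|.
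\]
The operator $T'$ contributes at most $C(1+|\xi|)J|\lambda_J|$, which is controlled by the term with the largest $M$. Inserting these bounds in \eqref{JW} proves the lemma.
\end{proof}

\subsection{Decay rates}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove $|\lambda_j|\lesssim\beta_j$. This is trivial unless $\beta_j\to0$, so we may use the reflection of Lemma \ref{reflect}. For each Whitney cube $W$ that meets $U$, we have $b_W\lesssim\beta(Q)$ for a nearby cube $Q$ of comparable size. Each $Q$ arises boundedly often. Apply \eqref{count} with $r=1$ and $t=C\beta_J$. By Proposition \ref{regular}(i),
\[
N(C'\beta_J)\lesssim\beta_J^{-1}+\sum_{j<J}\frac{\beta_j}{\beta_J}\lesssim J^{1/d}+\sum_{j<J}(J/j)^{1/d}\lesssim J.
\]
Thus $|\lambda_{nJ}|\lesssim\beta_J$ for a fixed integer $n$. The same proposition gives $\beta_J\lesssim\beta_{2nJ}$, and the upper bound follows.

The lower bound is trivial unless $\K$ is compact, since $\beta_j\le1$. For large $J$, choose $J$ cubes with $\beta(Q)\ge\beta_J/2$. By (a) and Lemma \ref{lower},
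\[
\beta_J\lesssim\sum_{M\le J}(M/J)^{3/4}|\lambda_M|.
\]
Take $J=nj$, where $n$ is a new large integer. The terms with $M\ge j$ add up to at most $C|\lambda_j|$. For $M<j$, the upper bound and Proposition \ref{regular}(i) give $|\lambda_M|\lesssim\beta_M\lesssim(J/M)^{1/2}\beta_J$. Therefore
\[
\beta_{nj}\le C|\lambda_j|+Cn^{-1/4}\beta_{nj},
\]
with $C$ independent of $n$. Fix $n$ so large that the last term can be absorbed. Then $\beta_j\lesssim\beta_{nj}\lesssim|\lambda_j|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{holder}]
If $\pO$ is $C^{1,\alpha}$, then $\beta(Q)\lesssim\ell(Q)^\alpha$. There are $O(\ell^{-d})$ cubes of side $\ell$, so $\beta_j\lesssim j^{-\alpha/d}$. For $\alpha=1$, the matching lower bound holds for every domain, by Proposition \ref{regular}(i).

For $\alpha<1$, take a $C^{1,\alpha}$ domain that has a chart with
\[
\varphi(z)=\sum_{k\ge0}\Lambda^{-k(1+\alpha)}\cos(\Lambda^kz_1),
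\]
where $\Lambda$ is a large power of $2$. Consider a ball of radius $\Lambda^{-k}$. The $k$-th term has flatness number at least $c\Lambda^{-k\alpha}$, where $c>0$ depends only on $d$. The later terms contribute at most $C\Lambda^{-k\alpha}\Lambda^{-1-\alpha}$, by their size. The earlier terms contribute at most $C\Lambda^{-k\alpha}\Lambda^{\alpha-1}$, by the size of their second derivatives. So for large $\Lambda$ we have $\beta_\varphi(z,\Lambda^{-k})\ge c\Lambda^{-k\alpha}/2$ for all $z$ and $k$. By (b), $\mm(c'\Lambda^{-k\alpha})\gtrsim\Lambda^{kd}$ for large $k$. Hence $\beta_j\gtrsim j^{-\alpha/d}$, and Theorem \ref{main} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{weyl}}\label{s4}

The last assertion of the theorem follows from Theorem \ref{main} and Proposition \ref{regular}(ii). From now on $\pO$ is $W^{2,d}$. Then $\beta_j\to0$, and we use the reflection \eqref{defR}.

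\subsection{Blow-up of the reflection}

A function in $W^{2,d}(\R^d)$ has a pointwise second order Taylor expansion almost everywhere \cite{CZ}. Fix a point $x\in\pO$ where this holds. Use coordinates $X$ with origin $x$ and $e_{d+1}=\nu_x$. Near $x$, the boundary lies within $o(|X|^2)$ of the paraboloid $X_{d+1}=-\frac12LX'\cdot X'$, where $L=L_x$. We extend $L$ by $Le_{d+1}=0$ and put
\[
\Omega_h=h^{-1}\Omega,\quad\Pi=\{X_{d+1}<0\},\quad t=-X_{d+1},\quad\Sigma=\operatorname{diag}(1,\dots,1,-1).
\]

\begin{lemm}\label{blowup}
There is a constant $c$, depending only on $\eta$, such that as $h\to0$,
\[
h^{-1}b(hX)\to t\,\mathbf b_x,\qquad\mathbf b_x=2(\tr L)I-4L-2c(\tr L)\Sigma.
\]
The convergence is locally uniform in $\Pi$, over the points $X$ for which $\delta$ is differentiable at $hX$.
\end{lemm}

\begin{proof}
The construction \eqref{defR} commutes with dilations. Let $\rho_h$, $R_h$ and $\delta_h$ be the objects attached to $\Omega_h$. The measures $h^{-1}(1_{\Omega_h}-1_\Pi)\df Y$ have locally bounded mass. They converge weakly to the measure $-\frac12LY'\cdot Y'\df Y'$ on $\partial\Pi$. With $\tau=X_{d+1}/s$, the radial symmetry of $\eta$ gives
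\[
\eta_s*1_{\Omega_h}(X)=\Psi(\tau)+\frac h2\Big(\frac{\Psi'(\tau)}sLX'\cdot X'-s(\tr L)\int\eta(Y',\tau)Y_1^2\df Y'\Big)+o(h),
\]
locally uniformly with all derivatives in $(X,s)$. So on $\{|X_{d+1}|<s\}$,
\[
\rho_h=X_{d+1}+h\big(\tfrac12LX'\cdot X'+(\tr L)s^2\psi(\tau)\big)+o(h)
\]
in the same sense, where $\psi$ is smooth and depends only on $\eta$.

Locally uniformly in $\Pi$, the boundary points of $\Omega_h$ nearest to $X$ converge to $(X',0)$. Hence $\delta_h\to t$, and $\nabla\delta_h\to-e_{d+1}$ wherever the gradient exists. Substituting in \eqref{defR}, we get $\Sigma R_h'=I+hV'+o(h)$, where
\[
V(X)=\big(LX'\cdot X'+c(\tr L)t^2\big)e_{d+1}+2tLX'.
\]
Consequently $b(hX)=h\big((\operatorname{div}V)I-V'-V'^{\,T}\big)+o(h)$. A direct computation gives
\[
\operatorname{div}V=2t(1-c)\tr L,\qquad V'+V'^{\,T}=4tL-4ct(\tr L)\,e_{d+1}\otimes e_{d+1},
\]
and the lemma follows.
\end{proof}

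The constant $c$ will drop out. Indeed, for $\theta\in S^{d-1}$ and $v=(i\theta,1)$ we have $\Sigma v\cdot\bar v=0$, so
\begin{equation}\label{symbol}
\mathbf b_xv\cdot\bar v=4\kappa(x,\theta).
\end{equation}

The space $\Hc(\Pi)$ of square integrable, curl-free and divergence-free fields on $\Pi$ has an explicit description. By the Fourier transform in $X'$, it is the image of $L^2(\R^d)$ under the isometry
\begin{equation}\label{fourier}
\phi\mapsto(2\pi)^{-d/2}\int e^{iX'\cdot\xi-t|\xi|}|\xi|^{1/2}v(\xi)\phi(\xi)\df\xi,\qquad v(\xi)=(i\xi/|\xi|,1).
\end{equation}

\begin{lemm}\label{proj}
The projections $P_h$ onto $\Hc(\Omega_h)$ converge strongly to the projection $P_\Pi$ onto $\Hc(\Pi)$.
\end{lemm}

\begin{proof}
Any compact set disjoint from $\partial\Pi$ meets $\Omega_h$ and $\Pi$ in the same set when $h$ is small. So weak limits of fields in $\Hc(\Omega_h)$ belong to $\Hc(\Pi)$.

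Conversely, let $F=\nabla|\cdot-Z|^{1-d}$ with $Z_{d+1}>0$. Then $1_{\Omega_h}F\in\Hc(\Omega_h)$ for small $h$, and $1_{\Omega_h}F\to1_\Pi F$ in $L^2$. Under \eqref{fourier}, the field $1_\Pi F$ corresponds to a nonzero multiple of $|\xi|^{-1/2}e^{-iZ'\cdot\xi-Z_{d+1}|\xi|}$. These functions span a dense subspace of $L^2(\R^d)$. So every element of $\Hc(\Pi)$ is a strong limit of elements of $\Hc(\Omega_h)$.

These two facts imply $P_h\to P_\Pi$ weakly. For orthogonal projections, this implies strong convergence.
\end{proof}

\subsection{Traces of powers}

Fix $0<\eps<1$ and truncate the symbol:
\[
a_h=h^{-1}b\,1_{\{\eps h<\delta<h/\eps,\ |b|<h/\eps^2\}}.
\]
Let $I_x=\{t:\eps<t<1/\eps,\ t|\mathbf b_x|<\eps^{-2}\}$, and put
\[
p_\eps(x,\xi)=4\kappa(x,\xi/|\xi|)\,|\xi|\int_{I_x}te^{-2t|\xi|}\df t.
\]

\begin{lemm}\label{moments}
For every integer $n\ge2$,
\[
\lim_{h\to0}h^d\tr T_{a_h}^n=(2\pi)^{-d}\int_{\pO}\int_{\R^d}p_\eps(x,\xi)^n\df\xi\df\sigma(x).
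\]
\end{lemm}

\begin{proof}
By the mean value property, the field $k_{y,i}=P[\eta_r(\cdot-y)e_i]$ represents the functional $F\mapsto F_i(y)$ on $\Hc(\Omega)$, for any $r<\delta(y)$. In particular, $\|k_{y,i}\|^2\lesssim\delta(y)^{-d-1}$. Writing $T_{a_h}$ as an integral of rank one operators, we get $\tr T_{a_h}^n=\int_\Omega\Theta_h(y)\df y$, where
\[
\Theta_h(y)=\sum_{i,l}(a_h)_{il}(y)\,\langle T_{a_h}^{n-1}k_{y,i},k_{y,l}\rangle.
\]
We have $h^{d+1}|\Theta_h|\le C_{\eps,n}$, and $\Theta_h$ vanishes unless $\eps h<\delta<h/\eps$.

Blow up at a point $x$ as above, along any sequence $h\to0$. The function $h^{d+1}\Theta_h(hX)$ is given by the same formula, for the domain $\Omega_h$ and the symbol $a_h(hX)$. By Lemma \ref{blowup}, these symbols converge boundedly and almost everywhere to $a^x(t)=t\,\mathbf b_x1_{I_x}(t)$. By Lemma \ref{proj}, the rescaled Toeplitz operators and the fields $k_{X,i}$ converge strongly. Therefore $h^{d+1}\Theta_h(hX)\to\Theta^x(t)$, where $\Theta^x$ is the corresponding expression for $\Pi$ and $a^x$. This holds whenever $t$ is not an endpoint of $I_x$ and $\delta$ is differentiable at all the points $hX$.

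By \eqref{fourier} and \eqref{symbol}, the Toeplitz operator of $a^x$ on $\Hc(\Pi)$ is multiplication by $p_\eps(x,\cdot)$, and
\[
\Theta^x(t)=(2\pi)^{-d}\int p_\eps^{n-1}\,|\xi|e^{-2t|\xi|}\,a^x(t)v\cdot\bar v\df\xi.
\]
Hence $\int_0^\infty\Theta^x(t)\df t=(2\pi)^{-d}\int p_\eps^n\df\xi$.

Take a continuous partition of unity $\{\zeta\}$ near $\pO$, subordinate to the charts. In a chart with vertical unit vector $e$, write $y=x-h\tau e$ with $x\in\pO$. Then $\mathrm dy=h(e\cdot\nu_x)\df\sigma(x)\df\tau$ and $t=\tau\,e\cdot\nu_x$, and only $0<\tau<C_\eps$ contributes. By Fubini's theorem, the convergence above holds for almost every $(x,\tau)$. Dominated convergence now gives
\[
h^d\int_\Omega\zeta\Theta_h\df y\to\int_{\pO}\zeta(x)\int_0^\infty\Theta^x(t)\df t\df\sigma(x).
\]
Summing over the partition of unity completes the proof.
\end{proof}

\subsection{Asymptotics of the counting function}

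\begin{proof}[Proof of Theorem \ref{weyl}]
Let $G(x)=\sup_{0<r<r_0}\beta(x,r)/r$, with $r_0$ small. By \eqref{compare} and \eqref{poincare}, $G\in L^d(\pO)$. For a Whitney cube $W$, let $\Delta_W$ be the surface ball of radius $\ell(W)$ about a boundary point nearest to $W$. If $U$ is thin enough, Lemma \ref{reflect} gives $b_W\lesssim\ell(W)G$ on $\Delta_W$.

The sets $\Delta_W$ have measure $\asymp\ell(W)^d$ and bounded overlap at each scale. Since $d\ge2$, any family $\mathcal W$ of Whitney cubes therefore satisfies
\begin{equation}\label{shadow}
\sum_{W\in\mathcal W}b_W\lesssim\int_{\pO}G(x)\,\ell_{\mathcal W}(x)^{1-d}\df\sigma(x),
\end{equation}
where $\ell_{\mathcal W}(x)=\inf\{\ell(W):W\in\mathcal W,\ x\in\Delta_W\}$ and $\inf\emptyset=\infty$. If $b_W>t$, then $\ell(W)\gtrsim t/G$ on $\Delta_W$. Thus $\sum_{b_W>t}b_W/t\lesssim t^{-d}$. Lemma \ref{toeplitz} with $r=1/2$ now gives $N(t;T_{|b|^2})\lesssim t^{-d/2}$. In view of Lemma \ref{energy}, Ky Fan's inequality and \eqref{NQ2}, it suffices to prove that
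\begin{equation}\label{goal}
\lim_{h\to0}h^dN_\pm(h;T_b)=4^dC_\pm.
\end{equation}

We first estimate the truncation error. Let $0<\tau<1/2$, and apply Lemma \ref{toeplitz} with $r=1$ to $h^{-1}b-a_h$. Only cubes with $b_W>\tau h$ contribute. Each of them satisfies at least one of
\[
\ell(W)\gtrsim h/\eps,\qquad\ell(W)\lesssim\eps h,\qquad\big(\ell(W)\lesssim h/\eps\text{ and }b_W\ge h/\eps^2\big).
\]
In the last two cases, $G\ge c\tau/\eps$ on $\Delta_W$. So \eqref{shadow} yields
\begin{equation}\label{error}
h^dN(2\tau;T_{h^{-1}b-a_h})\lesssim\tau^{-1}\eps^{d-1}\|G\|_{L^1}+\tau^{-d}\int_{\{G\ge c\tau/\eps\}}G^d\df\sigma.
\end{equation}
The right side does not depend on $h$ and tends to $0$ as $\eps\to0$.

Next let $\mu_j$ be the eigenvalues of $T_{a_h}$, and let $\mathrm{vol}$ denote the measure $(2\pi)^{-d}\df\xi\df\sigma$. Consider the finite measures with masses $h^d\mu_j^2$ at the points $\mu_j$. They are supported in $[-\eps^{-2},\eps^{-2}]$. By Lemma \ref{moments} and polynomial approximation, they converge weakly to the image of $p_\eps^2\,\mathrm{vol}$ under $p_\eps$. So for $s>0$, all limit points of $h^dN_\pm(s;T_{a_h})$ as $h\to0$ lie between $\mathrm{vol}\{\pm p_\eps>s\}$ and $\mathrm{vol}\{\pm p_\eps\ge s\}$.

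As $\eps\downarrow0$, the function $p_\eps$ keeps its sign and increases in modulus to $p=\kappa(x,\xi/|\xi|)/|\xi|$. In polar coordinates,
\[
\mathrm{vol}\{\pm p>s\}=\mathrm{vol}\{\pm p\ge s\}=4^dC_\pm s^{-d}.
\]
Take $s=1\pm2\tau$, and combine these facts with \eqref{error} by Ky Fan's inequality. Letting $h\to0$, then $\eps\to0$, and then $\tau\to0$, we obtain \eqref{goal}.

Finally, $C_++C_->0$ because $|\lambda_j|\gtrsim\beta_j\gtrsim j^{-1/d}$.
\end{proof}

\section{Proof of Theorem \ref{plane}}\label{s5}

We identify $\R^2$ with $\mathbb C$ and put $q=k-1+\alpha$.

\subsection{Upper bounds in 2D}

\begin{proof}[Proof of Theorem \ref{plane}(i)]
Let $\gamma$ be a regular periodic $C^{k,\alpha}$ parametrization of a component of $\pO$. Choose a complex-valued $\phi\in C_c^\infty(\R)$ with $\int s^l\phi(s)\df s=i^l$ for $0\le l\le k+1$, and set
\[
\Gamma(x+iy)=\int\gamma(x+ys)\phi(s)\df s.
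\]
This map is $C^1$. On the real axis, $\Gamma=\gamma$ and $\partial_y\Gamma=i\gamma'$. So $\Gamma$ is a diffeomorphism from a thin strip, taken modulo the period, onto a neighborhood of the curve, and $\delta(\Gamma(x+iy))\asymp|y|$. Define a reflection near each component by $R(\Gamma(z))=\Gamma(\bar z)$. In two dimensions, $A=I$ wherever $R'$ is anticonformal. Hence
\[
|b(\Gamma(z))|\lesssim|\bar\partial\Gamma(z)|+|\bar\partial\Gamma(\bar z)|.
\]
Moreover,
\[
2\bar\partial\Gamma(x+iy)=\int\gamma'(x+ys)(1+is)\phi(s)\df s,
\]
and the moments of $(1+is)\phi(s)$ of order at most $k$ vanish. Taylor's formula for $\gamma'$ gives $|\bar\partial\Gamma|\lesssim|y|^q$. Thus $b_W\lesssim\ell(W)^q$. There are $O(\ell^{-1})$ Whitney squares of side $\ell$. Taking $0<r<\min\{1,1/q\}$ in \eqref{count} and summing over dyadic $\ell$, we get for small $t$
\begin{equation}\label{sum2d}
N(Ct)\lesssim t^{-r}+t^{-r}\sum_{\ell\gtrsim t^{1/q}}\ell^{qr-1}\lesssim t^{-1/q}.
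\end{equation}
This means that $|\lambda_j|=O(j^{-q})$.

If $\alpha=1$, then $\gamma^{(k+1)}\in L^\infty$, and we may subtract from $\gamma'$ a polynomial of degree $k$. For a square $W$ of side $\ell$, this gives $b_W\lesssim\ell^k\omega(x,\ell)$ for all $x$ in an interval of length $\ell$ with $\gamma(x)$ near $W$. Here
\[
\omega(x,\ell)=\inf_{c\in\mathbb C}\frac1\ell\int_{|s-x|<C\ell}|\gamma^{(k+1)}(s)-c|\df s.
\]
The function $\omega$ is bounded and tends to $0$ almost everywhere as $\ell\to0$. Hence $\sum_{\ell(W)=\ell}b_W^r=o(\ell^{kr-1})$, and \eqref{sum2d} improves to $N(t)=o(t^{-1/k})$.
\end{proof}

\subsection{Lacunary curves and optimality}

We use the classical expression of $\K$ through Grunsky coefficients, as in \cite{JL}, and derive the formula we need.

\begin{proof}[Proof of Theorem \ref{plane}(ii)]
We choose powers of two $16\le J_1<J_2<\cdots$ and a weight $w$ on the positive integers.
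\begin{itemize}
\item For the first assertion, let $J_l=2^{l+3}$ and $w(M)=M^{-q}$.
\item For the second, choose $J_l$ so that $\eps_{J_l/4}\le4^{-l}$. Let $w(M)=2^{-l}M^{-k}$ for $J_{l-1}<M\le J_l$, where $J_0=0$.
\end{itemize}
In both cases $w$ is decreasing, $w(\lceil M/2\rceil)\lesssim w(M)$, and $\sum_{J_l\ge M}w(J_l)\lesssim w(M)$. For small $\eps>0$, put
\[
\psi(z)=z+\eps\sum_l\frac{w(J_l)}{J_l}z^{1-J_l},\qquad\gamma(t)=\psi(e^{it}).
\]
In the first case $\gamma$ is $C^{k,\alpha}$, being a Weierstrass type series with $0<\alpha<1$. In the second case it is $C^{k+1}$. For $|z|=|\zeta|=1$,
\[
\frac{\psi(z)-\psi(\zeta)}{z-\zeta}=1-U,\qquad U=\eps\sum_l\frac{w(J_l)}{J_l}\sum_{\substack{m+n=J_l\\ m,n\ge1}}z^{-m}\zeta^{-n}.
\]
Since $|U|\lesssim\eps$, the curve $\gamma$ is regular and simple. Let $\Omega$ be its interior.

For a series $F=\sum_{m,n\ge1}F_{mn}z^{-m}\zeta^{-n}$, define
\[
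F_{[M]}=M\max_{m+n=M}|F_{mn}|,\qquad\|F\|=\sup_M\frac1{w(M)}\sum_{M'\ge M}F_{[M']}.
\]
A coefficient of a product is a sum of at most $\min\{M_1,M_2\}$ terms for each pair of total degrees $M_1,M_2$. Hence
\[
(F\tilde F)_{[M]}\le2\sum_{M_1+M_2=M}F_{[M_1]}\tilde F_{[M_2]}.
\]
One of $M_1,M_2$ is at least $M/2$, so $\|F\tilde F\|\lesssim\|F\|\|\tilde F\|$. As $\|U\|\lesssim\eps$, it follows that
\[
-\log(1-U)=\sum_{m,n\ge1}c_{mn}z^{-m}\zeta^{-n}=U+V,\qquad\|V\|\lesssim\eps^2.
\]
The coefficients $c_{mn}$ are real and absolutely summable.

In the parameter $t$, the kernel of $\K$ is
\[
\frac1{2\pi}\partial_s\arg(\gamma(s)-\gamma(t))=\frac1{4\pi}+\frac1{2\pi}\partial_s\sum_{m,n}c_{mn}\sin(mt+ns).
\]
Integration by parts gives $\K[\cos nt]=\frac12\sum_mnc_{mn}\cos mt$. The functions $n^{-1/2}\cos nt$ are orthonormal for an equivalent norm on $H^{1/2}(\pO)$ modulo constants. On their span, $\K$ has the matrix $(\frac12\sqrt{mn}\,c_{mn})$.

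Let $J=J_l$, and consider the block $J/4<m,n<3J/4$ of this matrix. The contribution of $U$ lies on the single antidiagonal $m+n=J$, and its entries are at least $\eps w(J)/8$. The contribution of $V$, estimated one antidiagonal at a time, has norm at most
\[
C\sum_{M\ge J/2}V_{[M]}\lesssim\eps^2w(J).
\]
Fix $\eps$ small. Then all $J/2-1$ singular values of the block are at least $\eps w(J)/16$. Singular values for equivalent norms are comparable, so
\[
|\lambda_{J_l/4}|\gtrsim w(J_l)\qquad(l=1,2,\dots).
\]
In the first case, monotonicity gives $|\lambda_j|\gtrsim j^{-q}$ for all $j$, and part (i) gives the reverse inequality. In the second case, $|\lambda_j|\gtrsim2^{-l}j^{-k}\ge2^l\eps_jj^{-k}$ for $j=J_l/4$. This completes the proof.
\end{proof}

\end{document}
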